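\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsfonts,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\def\eps{\varepsilon}
\def\dist{\mathrm{dist}}

\begin{document}

\title{On the correlation of characteristic polynomials at the quantum Hall plateau transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the normalized correlation function $F(\omega)$ of two characteristic polynomials of the
Chalker--Coddington network of linear size $L$ with tunnelling probability $p$. We find $\log|F|$ up to
constant factors (on average in $\omega$), uniformly across the plateau transition $p=1/2$. Its order is
$L^2\omega^2(\omega+|p-1/2|+L^{-3/2})^{-2/3+o(1)}$. In particular, the law $L^2\omega^{4/3+o(1)}$ predicted by the
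sigma model with a topological term holds at the transition. All zeros of $F$ are real, and at $p=1/2$ every limit of $F$ on
its natural scale $\omega=L^{-3/2+o(1)}$ is an entire function of order $4/3$.
\end{abstract}

\section{Introduction}

The Chalker--Coddington network \cite{CC} is a random unitary $N\times N$ matrix $U$, which we define on the box
$\Lambda_L=[-L,L]^2\cap\mathbb{Z}^2$. For each vertex $v\in\Lambda_L$, join the midpoints of the four edges of
$\mathbb{Z}^2$ at $v$ by four segments forming a square, and orient them counterclockwise. These segments are the
\emph{links attached to $v$}, and their endpoints are the \emph{nodes}. Rows and columns are indexed by the links, so
$N=4(2L+1)^2$.

Let $S_{yx}=0$ unless the link $y$ starts at the node where $x$ ends. The midpoint of an edge $uv$ of $\Lambda_L$ has one
incoming and one outgoing link attached to each of $u$ and $v$. Listing both pairs in the order $u,v$, we take the
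corresponding block of $S$ to be
\begin{equation}\label{S}
\begin{pmatrix}\sqrt{1-p}&\sqrt{p}\\-\sqrt{p}&\sqrt{1-p}\end{pmatrix},\qquad 0<p<1 .
\end{equation}
Every other node has one incoming and one outgoing link, and its block is $1$ (reflecting boundary). Then
\begin{equation}\label{U}
U=\mathrm{diag}\{e^{i\alpha_x}\}\,S,
\end{equation}
where the phases $\alpha_x$ are independent and uniform on $[0,2\pi)$.

This is the standard model of the integer quantum Hall effect (see the review \cite{KOK}). The regions $p<1/2$ and
$p>1/2$ represent two adjacent Hall plateaus, and the self-dual point $p=1/2$ represents the transition between them.
Localization for $p$ close to $0$ or $1$ was proved in \cite{ABJ}. The spectral statistics at $p=1/2$ are believed to be
neither Poisson nor Wigner--Dyson.

A basic spectral correlation function is the second mixed moment of the characteristic polynomials, known in physics as the
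autocorrelation function of spectral determinants \cite{HKS,KKS}:
\begin{equation}\label{F2}
F_2(\theta_1,\theta_2)=\mathbf{E}\big\{\det(1-e^{i\theta_1}U)\det(1-e^{-i\theta_2}U^*)\big\}.
\end{equation}
It depends only on the frequency $\omega=\theta_1-\theta_2$, and we normalize it by
\begin{equation}\label{F}
F(\omega)=e^{-iN\omega/2}\,F_2(\omega,0)/F_2(0,0).
\end{equation}
If $U$ is replaced by a Haar unitary matrix, then $F(\tau/N)\to\sin(\tau/2)/(\tau/2)$ (see \cite{HKS}). If $U$ has
independent uniform eigenphases, then $F(\tau/\sqrt N)=\cos^N(\tau/2\sqrt N)\to e^{-\tau^2/8}$.

Kettemann and Tsvelik \cite{KT} proposed to use this correlation function as a probe of the plateau transition. For a
disordered electron gas they reduced it, non-rigorously, to the $O(3)$ sigma model with a topological term, and concluded
that it has an anomalous dependence on $L$ when the Hall conductance is $1/2$. According to Affleck \cite{Af}, the sigma
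model is massless there, and the fields coupled to $\omega$ and to the deviation from criticality both have dimension $1/2$.
By scaling, this predicts
\begin{equation}\label{pred}
|\log|F(\omega)||\approx L^2\omega^{4/3},\qquad p=1/2,\quad L^{-3/2}\ll\omega\ll1,
\end{equation}
with a crossover to Gaussian behaviour at $\omega\approx|p-1/2|$. For the network itself, Zirnbauer \cite{Z} showed by
Grassmann integration that the critical $F_2(0,0)$ is exactly the partition function of the $SU(2)$-symmetric six-vertex
model. A real frequency acts in that model as an imaginary staggered field, so the weights become complex. As far as we know,
(\ref{pred}) has not been proved for any model of the quantum Hall transition.

In this paper we prove (\ref{pred}) and the crossover, with bounds that are sharp up to constants. They are stated in terms of
two quantities of the random-cluster model with $q=4$, which are defined in Section 2.1. The first is the probability
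$\pi_2(r)$ that the critical interface through a given link reaches distance $r$. The second is the correlation length
$\xi=\xi(p)$, which is infinite for $p=1/2$. For $0<\omega\le1$ set
\begin{equation}\label{scales}
\lambda(r)=r^2\pi_2(r),\qquad \rho(\omega)=\max\{r\in\mathbb{N}:\ \omega\lambda(r)\le1\},
\end{equation}
\begin{equation}\label{Phi}
R=\min\{L,\xi,\rho(\omega)\},\qquad \Phi(\omega)=(L/R)^2\,\omega^2\lambda(R)^2 .
\end{equation}

\begin{theorem}\label{thm:1}
There are absolute constants $c,C>0$ and $\omega_0\in(0,1)$ such that for all $L\ge1$, $p\in[1/4,3/4]$ and
$0<\omega\le\omega_0$
\begin{gather}
|F(\omega)|\le e^{-c\Phi(\omega)},\label{T1}\\
\frac1\omega\int_0^\omega\log|F(s)|\,ds\ge-C\Phi(\omega),\label{T2}\\
c\,\Phi(\omega)\le\log F(i\omega)\le C\Phi(\omega).\label{T3}
\end{gather}
Moreover,
\begin{equation}\label{T4}
\Phi(\omega)=L^2\omega^2\delta^{-2/3+o(1)}\quad\text{as}\quad\delta:=\omega+|p-1/2|+L^{-3/2}\to0 .
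\end{equation}
\end{theorem}

By (\ref{T1}), (\ref{T2}) and Markov's inequality,
$c\Phi(\omega)\le-\log|F(s)|\le C\eps^{-1}\Phi(\omega)$ for all $s\in[\omega/2,\omega]$ outside a set of measure
$\eps\omega$. For $p=1/2$ this is (\ref{pred}). The next theorem shows that an exceptional set is unavoidable. Denote by
$\nu(\omega)$ the number of zeros of $F$ in $(0,\omega]$, counted with multiplicity.

\begin{theorem}\label{thm:2}
For every $p$, all zeros of $F$ are real. For $p=1/2$ the following holds.

(i) $\nu(\omega)=0$ for $\omega\le c/\lambda(L)$, and
\[
c\,L^2/\rho(\omega)^2\le\nu(\omega)\le C L^2/\rho(\omega)^2,\qquad C/\lambda(L)\le\omega\le\omega_0 .
\]
Here $\lambda(L)=L^{3/2+o(1)}$ and $\rho(\omega)^{-2}=\omega^{4/3+o(1)}$.

(ii) The functions $\tau\mapsto F(\tau/\lambda(L))$ form a normal family on $\mathbb{C}$. Every limit $f$ as $L\to\infty$ is an
even entire function of order $4/3$ with $f(0)=1$ and with real zeros only. As $\tau\to+\infty$, it has $\tau^{4/3+o(1)}$
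zeros in $(0,\tau]$, and
\[
\log f(i\tau)=\tau^{4/3+o(1)},\qquad |f(\tau)|\le\exp\{-\tau^{4/3-o(1)}\}.
\]
\end{theorem}

Thus the critical characteristic polynomials decorrelate on the scale $N^{-3/4+o(1)}$. This lies strictly between the
Wigner--Dyson scale $N^{-1}$ and the Poisson scale $N^{-1/2}$, and the limit is neither the sine kernel nor a Gaussian. For
fixed $p\ne1/2$, Theorem \ref{thm:1} gives the Poisson scale. Note that $F$ is an annealed quantity. The length $\xi$ is not
the localization length of $U$, and we make no claim about eigenvectors. We also do not prove that the limit $f$ is unique.

The proofs rely on the crossing estimates of Duminil-Copin, Sidoravicius and Tassion \cite{DST} and on the near-critical theory
of Duminil-Copin and Manolescu \cite{DM}. They also rely on two exponents of the $q=4$ model, which were recently obtained by Chen,
Duminil-Copin, He, Jacopin, Krachun, Manolescu and Xia \cite{Ch} from the free field limit of the six-vertex model
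\cite{DKLM}. Everything we take from these papers is listed in Proposition \ref{p:RC}. Those results concern positive
measures without a staggered field, and our task is to pass from them to the oscillating sum $F$.

Section 2 represents $F$ as an average over loops, and Section 3 outlines the argument. Section 4 contains the preliminary
estimates. Both theorems are proved in Section 5. Two technical lemmas are proved in Section 6.

\subsection{Notation}
The letters $c,C$ stand for positive constants which do not depend on $L$, $p$, $\omega$ or the boundary conditions, and which
may change from line to line. We write $a\asymp b$ if $ca\le b\le Ca$. In addition:
\begin{itemize}
\item $t=\log(p/(1-p))$, so that $|t|\le\log3$ in Theorem \ref{thm:1};
\item $\Lambda_r(v)=v+\Lambda_r$, and distances are taken in the $\ell^\infty$ norm, a link being placed at the vertex to which
it is attached;
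\item an \emph{$n$-box} $D$ is a rectangle in $\mathbb{Z}^2$ with between $n$ and $3n$ vertices on each side; $\partial D$ is
the set of its vertices having a neighbour outside $D$; the \emph{links of $D$} are those attached to its vertices;
\item $|\ell|$ is the number of links of a loop $\ell$, and $\ell$ is \emph{inside} $D$ if all its links are attached to
$D\setminus\partial D$;
\item $X_D$ is the number of links of $D$ whose loops are not inside $D$, and
\begin{equation}\label{Q}
Q^\circ_D=\sum_{\ell\text{ inside }D}|\ell|^2,\qquad Q_D=Q_D^\circ+X_D^2 ;
\end{equation}
\item $n_*=\min\{L,\xi\}$ and $\Psi(\omega)=L^2/\rho(\omega)^2$.
\end{itemize}

\section{Loop representation}

\subsection{The random-cluster model}
A configuration $\eta$ declares each edge open or closed. At the midpoint of a closed edge we join each incoming link to the
outgoing link attached to the same vertex. At the midpoint of an open edge we join it to the other outgoing link. This splits
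the links into loops, which are the interfaces between the open clusters and the dual clusters. The quantities (\ref{Q})
depend only on the edges of $D$.

The random-cluster measure with $q=4$ on a rectangle $D$ is
\begin{equation}\label{phi}
\phi^\zeta_{D,t}(\eta)\ \propto\ (2e^t)^{|\eta|}\,4^{k(\eta,\zeta)} .
\end{equation}
Here $|\eta|$ is the number of open edges of $D$. The boundary condition $\zeta$ is a configuration of the remaining edges
of $\mathbb{Z}^2$, finitely many of which are open, and $k(\eta,\zeta)$ is the number of clusters meeting $D$. We use the same
symbol for a measure and its expectation. The free and the wired conditions are denoted by $0$ and $1$, and
\[
\langle\,\cdot\,\rangle_t=\phi^0_{\Lambda_L,t}[\,\cdot\,].
\]
We freely use the domain Markov property and monotonicity in the boundary conditions \cite{G}. Planar duality sends $t$ to
$-t$, and the critical point is $t=0$. The infinite-volume measure $\phi_t$ is unique for all $t$ (see \cite{DST,G}), so the
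probability $\phi_t[e]$ that an edge $e$ is open is continuous in $t$. We denote by $\xi=\xi_t$ the correlation length of
$\phi_t$ (see \cite[Section 1.2]{DM}) rounded up to a positive integer, with $\xi_0=\infty$.

Let $A_r(x)$ be the event that the loop through the link $x$ contains a link at distance at least $r$ from $x$. If $x$ is
attached to $v$, this event depends only on the edges of $\Lambda_r(v)$. For an edge $e$ at the origin set
\[
\pi_2(r)=\phi_0[A_r(x)],\qquad
\Delta_t(r)=\phi^1_{\Lambda_r,t}[e]-\phi^0_{\Lambda_r,t}[e],\qquad\Delta=\Delta_0 .
\]
These functions do not increase with $r$. For real $r\ge0$ they are evaluated at $\max\{1,\lceil r\rceil\}$, and they vanish at
$r=\infty$.

\subsection{Formula for $F$}
The next identity is the loop form \cite{BKW} of the vertex model of \cite{Z}. We derive it using principal minors, which are
the coefficients of the Grassmann integral for the determinant.

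\begin{lemma}\label{l:rep}
Let $S_A$ be the principal submatrix of $S$ indexed by a set $A$ of links. Then for all $\omega\in\mathbb{C}$
\begin{equation}\label{minors}
F_2(\omega,0)=\sum_Ae^{i\omega|A|}(\det S_A)^2
\end{equation}
and
\begin{equation}\label{rep}
F(\omega)=\Big\langle\prod_\ell\cos\frac{\omega|\ell|}{2}\Big\rangle_t ,
\end{equation}
where the product is over the loops formed by the links of $\Lambda_L$.
\end{lemma}

\begin{proof}
We have $\det(1-zU)=\sum_A(-z)^{|A|}\det S_A\prod_{x\in A}e^{i\alpha_x}$. Products of phases over different sets $A$ are
orthogonal, which gives (\ref{minors}).

Group the columns of $S_A$ by the node where the link ends, and the rows by the node where it starts. The matrix becomes block
diagonal, possibly with rectangular blocks. Hence $\det S_A=0$ unless $A$ has as many incoming as outgoing links at every
node. In that case $(\det S_A)^2$ is a product over the nodes. A node contributes $1$ if $A$ contains all or none of its links.
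It contributes $S_{yx}^2\in\{p,1-p\}$ if $A$ contains just one incoming link $x$ and one outgoing link $y$ out of four.

Now open the edges of $\Lambda_L$ independently with probability $p$, and close all other edges. In every case, the factor of a
node is the probability that the links of $A$ at this node are joined only to links of $A$. Thus $(\det S_A)^2$ is the
probability that $A$ is a union of loops. Since $\sum_\ell|\ell|=N$, we get
\begin{align*}
F_2(\omega,0)&=\sum_\eta p^{|\eta|}(1-p)^{E-|\eta|}\prod_\ell\big(1+e^{i\omega|\ell|}\big)\\
&=(1-p)^Ee^{iN\omega/2}\sum_\eta e^{t|\eta|}\prod_\ell2\cos\frac{\omega|\ell|}2,
\end{align*}
where $E$ is the number of edges. There is one loop for each cluster and one for each bounded face of $\eta$. By Euler's
formula, the number of loops is $2k(\eta,0)+|\eta|-|\Lambda_L|$. The factors $2$ therefore produce the weight (\ref{phi}), and
(\ref{rep}) follows.
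\end{proof}

\begin{remark}
The same computation gives (\ref{rep}) for arbitrary independent phases with $\mathbf{E}\,e^{i\alpha_x}=0$. The blocks
(\ref{S}) may also be replaced by random unitary matrices, independent of each other and of the phases, whose off-diagonal
entries have mean square modulus $p$. Both theorems hold for these ensembles as well.
\end{remark}

\section{Sketch of the proof of Theorem \ref{thm:1}}

Below the correlation length, a loop of diameter $r$ has about $\lambda(r)$ links. Its factor in (\ref{rep}) starts to
oscillate when $r$ reaches $\rho(\omega)$. So $R$ is the largest scale at which the loops are still critical and do not
oscillate. Each of the $(L/R)^2$ boxes of this size should contribute $\omega^2\lambda(R)^2$ to $-\log|F|$.

For (\ref{T1}) we move the absolute value inside the average and keep only the loops inside disjoint boxes of size slightly
smaller than $R$. Whatever happens outside such a box, the sum of the squared lengths of its loops is of order
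$\lambda(R)^2$ with probability bounded below (Section 5.1).

The lower bound (\ref{T2}) requires control of the cancellations in (\ref{rep}). It comes from the unitarity of $S$, which
forces the zeros of $F$ to be real. Then the average of $-\log|F|$ over $[0,\omega]$ is at most $C\log F(i\omega)$
(Section 4.2), and $F(i\omega)$ is the average of a positive function.

It remains to bound $F(i\omega)$ from above (Section 5.2). At $t=0$ we expand it in powers of $\omega$ and estimate all the
coefficients by products of two-arm probabilities (Section 4.3). The result is carried over to $t\ne0$ by a bound on the
density of the near-critical measure (Section 4.4). This covers the case $R=\rho(\omega)$. In the other cases the reality of the
zeros reduces the problem to the second coefficient.

\section{Preliminary results}

\subsection{Known estimates and the scales}

\begin{proposition}\label{p:RC}
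(a) There is an integer $K\ge2$ such that
$\frac12\phi_0[Y]\le\phi^\zeta_{D,0}[Y]\le2\phi_0[Y]$
for all $r\ge1$, $D\supset\Lambda_{Kr}$, all $\zeta$, and all $Y\ge0$ depending only on the edges of $\Lambda_r$.

(b) For $u=\pi_2$ and for $u=\Delta$, every $\eps>0$ and $1\le r\le r'$,
\[
c_\eps(r/r')^{1/2+\eps}\le u(r')/u(r)\le C_\eps(r/r')^{1/2-\eps}.
\]

(c) For every $a>0$, the $\phi_0$-expectation of the number of loops of diameter at least $ar$ which contain a link of
$\Lambda_r$ is bounded uniformly in $r$.

(d) For $0<|t|\le3$,
\[
|t|\,\xi_t^2\Delta(\xi_t)\asymp1,\qquad\Delta_t(r)\le C\Delta(\min\{r,\xi_t\}),\qquad
0\le\frac{d}{dt}\phi_t[e]\le C\sum_{r=1}^{\xi_t}r\Delta(r)^2 .
\]

(e) For $0<|t|\le3$, $D\supset\Lambda_{4r}$ and all $\zeta$, the $\phi^\zeta_{D,t}$-probability that some loop has links
attached both to $\Lambda_r$ and to the complement of $\Lambda_{2r}$ is at most $Ce^{-cr/\xi_t}$.
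\end{proposition}

Assertion (a) is the mixing property of \cite{DM}, see \cite[Proposition 2.3]{Ch}. Assertion (b) combines
quasi-multiplicativity \cite[Proposition 2.2]{Ch} with \cite[Theorem 1.2]{Ch} in the scale-to-scale form in which it is proved
(see \cite[Lemma 2.7]{Ch}). There $\pi_2$ is defined through an open and a dual-open arm starting on the two sides of a link.
A loop is bordered by such arms, and conversely the loop through the link encloses one of any two such arms. So the two
definitions agree up to a bounded shift of $r$. Assertion (c) follows from \cite[Lemma 2.6]{Ch}.

The second estimate in (d) is \cite[Theorems 1.3 and 1.6(iii)]{DM}. The other two are the scaling relations for the correlation
length and for the second derivative of the free energy \cite[Section 1.4]{DM}. Finally, the event in (e) implies both an open
and a dual-open crossing of an annulus. Thus (e) is the exponential decay under wired boundary conditions
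\cite[Proposition 2.13]{DM}, applied to the model if $t<0$ and to its dual if $t>0$.

From (b) with $\eps=1/10$ we obtain, for $u=\pi_2,\Delta$ and real $n\ge1$,
\begin{equation}\label{sums}
\sum_{0\le r\le3n}u(r)\le Cnu(n),\qquad\sum_{0\le r\le n}(r+1)u(r)^2\le Cn^2u(n)^2 .
\end{equation}
The following consequences of Proposition \ref{p:RC} are proved in Section 6.

\begin{lemma}\label{l:scales}
(i) For $0<\omega'\le\omega\le1$ and $\eps>0$ we have $\omega\lambda(\rho(\omega))\asymp1$ and
\begin{equation}\label{rho}
c_\eps(\omega/\omega')^{2/3-\eps}\le\rho(\omega')/\rho(\omega)\le C_\eps(\omega/\omega')^{2/3+\eps}.
\end{equation}
If $\lambda(L)\ge1$, then $\rho(1/\lambda(L))\asymp L$.

(ii) For $0<|s|\le|t|\le3$ the ratio $\xi_s/\xi_t$ obeys the bounds (\ref{rho}) with $|t/s|$ in place of $\omega/\omega'$.
Moreover, $|\phi_t[e]-\phi_0[e]|\le C\Delta(\xi_t)$.

(iii) $\Phi(\omega)\asymp\min\{\omega^2L^2\lambda(n_*)^2/n_*^2,\ \Psi(\omega)\}$, and (\ref{T4}) holds.
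\end{lemma}

In particular, $\Phi(s)\asymp\Phi(\omega)$ for $s\in[\omega/2,\omega]$, and
\begin{equation}\label{Psi}
c\,\omega/\omega'\le\Psi(\omega)/\Psi(\omega')\le C(\omega/\omega')^{3/2},\qquad0<\omega'\le\omega\le1 .
\end{equation}

\subsection{Zeros of $F$}
Circle theorems for ice-type models go back to \cite{SF}. We use the contraction of Asano \cite{As}. The bound (\ref{gauss})
below is the Gaussian inequality of Newman \cite{N} in our setting.

\begin{lemma}\label{l:LY}
There are $\omega_1,\dots,\omega_{N/2}\in(0,\pi]$ such that
\begin{equation}\label{prod}
F(\omega)=\prod_{j=1}^{N/2}\Big(1-\frac{\sin^2(\omega/2)}{\sin^2(\omega_j/2)}\Big).
\end{equation}
Consequently, for $0<\omega\le1$,
\begin{gather}
\nu(\omega)\log2\le\log F(i\omega)\le\omega^2\Big\langle\sum_\ell|\ell|^2\Big\rangle_t,\label{gauss}\\
\frac1\omega\int_0^\omega\log|F(s)|\,ds\ge-C\log F(i\omega).\label{aver}
\end{gather}
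\end{lemma}

\begin{proof}
Since $\|S\|=1$, the polynomial
\[
P(z)=\det(1+\mathrm{diag}\{z_x\}S)=\sum_A\det S_A\prod_{x\in A}z_x
\]
has no zeros in the open unit polydisc. The same holds for $P(z)P(w)$. Suppose that $a_0+a_1z+a_2w+a_3zw$ does not vanish for
$|z|,|w|<1$. Taking $z=w$ and considering the product of the roots, we find $a_0\ne0$ and $|a_3|\le|a_0|$. Hence
$a_0+a_3z\ne0$ for $|z|<1$. Applying this to each pair $(z_x,w_x)$ in turn, we see that
$\sum_A(\det S_A)^2\prod_{x\in A}z_x$ has no zeros in the open polydisc.

So the polynomial (\ref{minors}) in $z=e^{i\omega}$ has no zeros with $|z|<1$. It has none with $|z|>1$ either, because $F$ is
even by (\ref{rep}). It is real, has even degree $N$ and does not vanish at $z=1$. Its zeros can thus be paired as
$e^{\pm i\omega_j}$, which gives (\ref{prod}).

Put
\begin{equation}\label{aj}
a_j(\omega)=\frac{\sinh^2(\omega/2)}{\sin^2(\omega_j/2)},\qquad\text{so that}\qquad
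\log F(i\omega)=\sum_j\log(1+a_j(\omega)).
\end{equation}
If $\omega_j\le\omega$, then $a_j(\omega)\ge1$. Comparing the coefficients of $\omega^2$ in (\ref{rep}) and (\ref{prod}), we get
$\sum_j\sin^{-2}(\omega_j/2)=\frac12\langle\sum_\ell|\ell|^2\rangle_t$. These two facts imply (\ref{gauss}).

For (\ref{aver}), fix $j$ and substitute $y=\sin(s/2)/\sin(\omega_j/2)$. Then $y$ runs over an interval $[0,Y]$ with
$Y^2\le a_j(\omega)$, and $ds\le C\omega Y^{-1}dy$. Writing $\log_-=\max\{0,-\log\}$, we obtain
\[
\frac1\omega\int_0^\omega\log_-|1-y^2|\,ds\le\frac CY\int_0^Y\log_-|1-y^2|\,dy\le C\min\{Y^2,1\}
\le C\log(1+a_j(\omega)).
\]
It remains to sum over $j$.
\end{proof}

\subsection{Moments at the critical point}
Let $D$ be an $n$-box and let $\bar x=(x_1,\dots,x_k)$ be links of $D$, not necessarily distinct. Set
\begin{equation}\label{di}
d_i=\min\big\{\dist(x_i,\partial D),\ \min_{j\ne i}\dist(x_i,x_j)\big\}.
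\end{equation}
We need a lattice version, with a boundary, of the nearest-neighbour integral estimate used for imaginary chaos in
\cite{JSW}. It is proved in Section 6.

\begin{lemma}\label{l:sum}
For all $n,k\ge1$ we have $\sum_{\bar x}\prod_{i=1}^k\pi_2(d_i)\le\big(Cn^2\pi_2(n/\sqrt k)\big)^k$.
\end{lemma}

Let $\mathcal{E}(\bar x)$ be the event that, for every $i$, the loop through $x_i$ contains some $x_j$ with $j\ne i$ or is not
inside $D$.

\begin{lemma}\label{l:mom}
For every $n$-box $D$, every $\zeta$ and all $k,m\ge1$,
\begin{equation}\label{mom}
\sum_{\bar x}\phi^\zeta_{D,0}[\mathcal{E}(\bar x)]\le\big(Cn^2\pi_2(n/\sqrt k)\big)^k,\qquad
\phi^\zeta_{D,0}[Q_D^m]\le C_m\lambda(n)^{2m}.
\end{equation}
If $0<\omega\le1$ and $\rho(\omega)\le L$, then
\begin{equation}\label{expmom}
\Big\langle\prod_\ell\cosh(\omega|\ell|)\Big\rangle_0\le e^{C\Psi(\omega)} .
\end{equation}
\end{lemma}

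\begin{proof}
Put $r_i=\lfloor d_i/3K\rfloor$. On $\mathcal{E}(\bar x)$ all the events $A_{r_i}(x_i)$ occur. For the indices with $r_i\ge1$,
the boxes of radius $Kr_i$ around $x_i$ are disjoint and lie in $D$. By the Markov property and Proposition \ref{p:RC}(a),(b),
\[
\phi^\zeta_{D,0}[\mathcal{E}(\bar x)]\le\prod_{i:\,r_i\ge1}2\pi_2(r_i)\le\prod_{i=1}^kC\pi_2(d_i).
\]
Now Lemma \ref{l:sum} gives the first bound in (\ref{mom}).

The variable $Q_D$ counts the ordered pairs of links of $D$ which lie on the same loop inside $D$, or both lie on loops not
inside $D$. Hence $Q_D^m\le\sum_{\bar x}\mathbf{1}_{\mathcal{E}(\bar x)}$ with $k=2m$, and the second bound follows.

To prove (\ref{expmom}), give the loops independent uniform signs $\sigma_\ell$ and put $M=\sum_\ell\sigma_\ell|\ell|$. The
left side of (\ref{expmom}) equals $\mathbf{E}\,e^{\omega M}$. The moment $\mathbf{E}M^k$ is the sum over $\bar x$ of the
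probability that every loop contains an even number of the $x_i$. This event is contained in $\mathcal{E}(\bar x)$ for the
$L$-box $\Lambda_L$.

Write $\rho=\rho(\omega)$ and $\Psi=L^2/\rho^2\ge1$. Then $L/\sqrt k=\rho\sqrt{\Psi/k}$ and
$\omega L^2\pi_2(\rho)\le\Psi$. So (\ref{mom}) and Proposition \ref{p:RC}(b) yield
\[
\omega^k\,\mathbf{E}M^k/k!\le(C\Psi)^k\max\{1,(k/\Psi)^{3k/10}\}/k!\,.
\]
The terms with $k\le\Psi$ add up to at most $e^{C\Psi}$. Since $k!\ge(k/e)^k$, a term with $k>\Psi$ is at most
$2^{-k}(C\Psi/k)^{7k/10}\le2^{-k}e^{C\Psi}$. Summation over $k$ gives (\ref{expmom}).
\end{proof}

\subsection{Comparison with the critical measure}

\begin{lemma}\label{l:comp}
Let $D$ be an $n$-box, $|t|\le\log3$, and let $Y\ge0$ depend on the edges of $D$. Then for every $\zeta$
\[
\phi^\zeta_{D,t}[Y]\le e^{C(1+n^2/\xi_t^2)}\phi^\zeta_{D,0}[Y^2]^{1/2},\qquad
\phi^\zeta_{D,0}[Y]\le e^{C(1+n^2/\xi_t^2)}\phi^\zeta_{D,t}[Y^2]^{1/2}.
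\]
\end{lemma}

\begin{proof}
We may assume $t\ne0$. Let $g(s)=\log\sum_\eta(2e^s)^{|\eta|}4^{k(\eta,\zeta)}$. The density of $\phi^\zeta_{D,t}$ with respect
to $\phi^\zeta_{D,0}$ has second moment $e^{g(2t)-2g(t)+g(0)}$. With the roles of the two measures exchanged, the second moment
is $e^{g(t)-2g(0)+g(-t)}$. By the Cauchy--Schwarz inequality, it suffices to bound these two second differences of $g$.

We have $g'(s)=\sum_e\phi^\zeta_{D,s}[e]$. Let $|s|\le2|t|$, so that $\xi_s\ge c\,\xi_t$ by Lemma \ref{l:scales}(ii). If an
endpoint $v$ of $e$ is at distance $b\ge1$ from $\partial D$, then both $\phi^\zeta_{D,s}[e]$ and $\phi_s[e]$ lie between the
free and the wired probabilities in $\Lambda_b(v)$. Hence, by Proposition \ref{p:RC}(d) and Lemma \ref{l:scales}(ii),
\[
|\phi^\zeta_{D,s}[e]-\phi_0[e]|\le\Delta_s(b)+|\phi_s[e]-\phi_0[e]|\le C\Delta(b)+C\Delta(\xi_t).
\]
The resulting bound is trivially true for $b=0$ too. By (\ref{sums}), the oscillation of $g'$ on $[-2|t|,2|t|]$ is at most
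$Cn^2(\Delta(n)+\Delta(\xi_t))$. So the second differences are at most
\[
C|t|\,n^2\big(\Delta(n)+\Delta(\xi_t)\big)\le C\,\frac{n^2\Delta(n)}{\xi_t^2\Delta(\xi_t)}+C\,\frac{n^2}{\xi_t^2}.
\]
The first fraction is bounded for $n\le\xi_t$ by Proposition \ref{p:RC}(b), and it is at most $n^2/\xi_t^2$ for $n\ge\xi_t$.
\end{proof}

\section{Proof of the main theorems}
Throughout this section $|t|\le\log3$.

\subsection{The bound for real frequencies}

\begin{lemma}\label{l:box}
There are $c_0,C_0>0$ such that for all integers $1\le n\le\xi_t$ and all $\zeta$
\[
\phi^\zeta_{\Lambda_n,t}\big[c_0\lambda(n)^2\le Q^\circ_{\Lambda_n}\le C_0\lambda(n)^2\big]\ge c_0 .
\]
\end{lemma}

\begin{proof}
By the second inequality of Lemma \ref{l:comp}, it is enough to consider $t=0$. Let us show that
\begin{equation}\label{first}
\phi^\zeta_{\Lambda_n,0}[Q^\circ_{\Lambda_n}]\ge c\lambda(n)^2 .
\end{equation}
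For bounded $n$ this holds because the origin is isolated with probability at least $c$. Let $n$ be large, and set
$r=\lfloor n/2K\rfloor$ and $r_0=\lfloor ar\rfloor$. By Proposition \ref{p:RC}(b), we can fix $a>0$ so small that
$\pi_2(r_0)\ge2\pi_2(r)$.

Let $Y$ be the number of links $x$ of $\Lambda_r$ for which $A_{r_0}(x)$ occurs and $A_r(x)$ does not. Then
$\phi_0[Y]\ge r^2\pi_2(r)\ge c\lambda(n)$. Let $Y'$ be the number of loops through these links. These loops are inside
$\Lambda_{2r}$, and $\phi_0[Y']\le C$ by Proposition \ref{p:RC}(c). Since $Y\le(Y'Q^\circ_{\Lambda_{2r}})^{1/2}$, we get
\[
c\lambda(n)^2\le\phi_0[Y]^2\le\phi_0[Y']\,\phi_0[Q^\circ_{\Lambda_{2r}}]
\le C\phi^\zeta_{\Lambda_n,0}[Q^\circ_{\Lambda_n}].
\]
The last step uses Proposition \ref{p:RC}(a) and $Q^\circ_{\Lambda_{2r}}\le Q^\circ_{\Lambda_n}$. This proves (\ref{first}).

By (\ref{mom}), the second moment of $Q^\circ_{\Lambda_n}$ is at most $C\lambda(n)^4$. The Paley--Zygmund inequality shows
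that $Q^\circ_{\Lambda_n}\ge c\lambda(n)^2$ with probability at least some $c'>0$. By Markov's inequality,
$Q^\circ_{\Lambda_n}>C_0\lambda(n)^2$ has probability at most $c'/2$ if $C_0$ is large.
\end{proof}

\noindent\textbf{Proof of (\ref{T1}).}
Since $R\le\rho(\omega)$, we have $\omega\lambda(R)\le C$. Put $n=\max\{1,\lfloor aR\rfloor\}$. By Proposition
\ref{p:RC}(b), we can fix $a\in(0,1)$ and $\omega_0$ so small that
\[
C_0\,\omega^2\lambda(n)^2\le1,\qquad0<\omega\le\omega_0 .
\]
The box $\Lambda_L$ contains $m\ge c(L/n)^2$ disjoint translates $D_1,\dots,D_m$ of $\Lambda_n$. Let $G_j$ be the event of
Lemma \ref{l:box} for $D_j$. On $G_j$, every loop inside $D_j$ has $\omega|\ell|\le1$. As $0\le\cos y\le e^{-y^2/2}$ for
$|y|\le1$, on this event
\[
\prod_{\ell\text{ inside }D_j}\Big|\cos\frac{\omega|\ell|}2\Big|\le e^{-\kappa},\qquad
\kappa=c_0\,\omega^2\lambda(n)^2/8\le1 .
\]
We bound all other factors in (\ref{rep}) by $1$ in absolute value. Conditionally on the edges outside $D_j$, the event $G_j$
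has probability at least $c_0$. Therefore
\[
|F(\omega)|\le\Big\langle\prod_{j=1}^m\big(1-(1-e^{-\kappa})\mathbf{1}_{G_j}\big)\Big\rangle_t
\le\big(1-c_0(1-e^{-\kappa})\big)^m\le e^{-cm\kappa}.
\]
Since $n\asymp R$, we have $m\kappa\ge c\Phi(\omega)$.\hfill$\Box$

\subsection{The bound for imaginary frequencies}

\begin{lemma}\label{l:var}
We have $\big\langle\sum_\ell|\ell|^2\big\rangle_t\le C(L/n_*)^2\lambda(n_*)^2$.
\end{lemma}

\begin{proof}
Write $n=n_*$. Partition the vertices of $\Lambda_L$ into rectangles $D$ with between $n$ and $2n$ vertices on each side. The
Markov property, Lemma \ref{l:comp} and (\ref{mom}) with $m=4$ give $\langle Q_D^2\rangle_t\le C\lambda(n)^4$.

Let $|\ell|_D$ be the number of links of $D$ on the loop $\ell$. Then $\sum_\ell|\ell|_D^2\le Q_D$. Let $H_{DD'}$ be the event
that some loop contains links of both $D$ and $D'$. Applying the Cauchy--Schwarz inequality to the sum over $\ell$, and then
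H\"older's inequality to the average, we obtain
\begin{equation}\label{var}
\Big\langle\sum_\ell|\ell|^2\Big\rangle_t\le\sum_{D,D'}\big\langle Q_D^{1/2}Q_{D'}^{1/2}\mathbf{1}_{H_{DD'}}\big\rangle_t
\le C\lambda(n)^2\sum_{D,D'}\langle\mathbf{1}_{H_{DD'}}\rangle_t^{1/2}.
\end{equation}
If $n=L$, the number of terms is bounded and we are done.

Let $n=\xi_t$. We must allow for long loops along $\partial\Lambda_L$, which do occur for $p>1/2$. Put
$b_D=\dist(D,\partial\Lambda_L)$ and $d=\dist(D,D')$. Assume that $b_D\ge b_{D'}$, and set
$r=\lfloor\min\{d,b_D\}/4\rfloor$. If $r\ge2n$ and $v\in D$, then
\[
D\subset\Lambda_r(v),\qquad D'\cap\Lambda_{2r}(v)=\emptyset,\qquad\Lambda_{4r}(v)\subset\Lambda_L .
\]
So the probability of $H_{DD'}$ is at most $Ce^{-cr/n}$ by Proposition \ref{p:RC}(e). For $r<2n$ this bound is trivial. Hence,
for all pairs,
\[
\langle\mathbf{1}_{H_{DD'}}\rangle_t^{1/2}\le Ce^{-cd/n}+Ce^{-c(b_D+b_{D'})/n}.
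\]
The sum of the first term over $D,D'$ is at most $C(L/n)^2$. The same is true of the second term, since
$\sum_De^{-cb_D/n}\le CL/n$. Substitution into (\ref{var}) finishes the proof.
\end{proof}

\begin{lemma}\label{l:im}
For $0<\omega\le1$ we have $\log F(i\omega)\le C\Phi(\omega)$.
\end{lemma}

\begin{proof}
If $R=n_*$, this follows from (\ref{gauss}) and Lemma \ref{l:var}. Otherwise $R=\rho(\omega)\le\min\{L,\xi_t\}$, and so
$1+L^2/\xi_t^2\le2\Psi(\omega)\le C\Phi(\omega)$. We apply Lemma \ref{l:comp} to $D=\Lambda_L$ and use
$\cosh^2y\le\cosh2y$ together with (\ref{expmom}):
\[
F(i\omega)=\Big\langle\prod_\ell\cosh\frac{\omega|\ell|}2\Big\rangle_t
\le e^{C(1+L^2/\xi_t^2)}\Big\langle\prod_\ell\cosh(\omega|\ell|)\Big\rangle_0^{1/2}\le e^{C\Phi(\omega)}.\qedhere
\]
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:1}}
Lemma \ref{l:im} is the upper bound in (\ref{T3}). Combined with (\ref{aver}), it gives (\ref{T2}). By (\ref{aver}) and
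(\ref{T1}),
\[
C\log F(i\omega)\ge-\frac1\omega\int_0^\omega\log|F(s)|\,ds\ge\frac c\omega\int_{\omega/2}^\omega\Phi(s)\,ds
\ge c\,\Phi(\omega),
\]
which is the lower bound in (\ref{T3}). Relation (\ref{T4}) is a part of Lemma \ref{l:scales}.\hfill$\Box$

\subsection{Proof of Theorem \ref{thm:2}}
The zeros are real by (\ref{prod}). Let $p=1/2$, so that $n_*=L$. By Lemma \ref{l:scales},
\begin{equation}\label{crit}
\Phi(\omega)\le C\min\{\omega^2\lambda(L)^2,\Psi(\omega)\},\qquad\text{and}\qquad
\Phi(\omega)\asymp\Psi(\omega)\ \text{ if }\ \omega\ge1/\lambda(L).
\end{equation}

(i) By (\ref{gauss}) and (\ref{T3}), $\nu(\omega)\le C\Phi(\omega)$. This proves the upper bound, and shows that
$\nu(\omega)<1$ for $\omega\le c/\lambda(L)$.

For the lower bound write $\nu_*(y)=\#\{j:\omega_j\le y\}$, which equals $\nu(y)$ for $y<\pi$. For $y>\omega_0$ we have
$\nu_*(y)\le N\le C\Psi(\omega_0)$. Hence (\ref{Psi}) implies
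\begin{equation}\label{double}
\nu_*(Bh)\le CB^{3/2}\Psi(h),\qquad0<h\le\omega_0,\quad B\ge1 .
\end{equation}
Let $1/\lambda(L)\le h\le\omega_0$. By (\ref{T3}), (\ref{crit}) and (\ref{Psi}), we can fix a constant $B_0$ so large that
\[
\log F(ih)-\log F(ih/B_0)\ge c\Psi(h).
\]
According to (\ref{aj}), the contribution of $\omega_j$ to the left side is
\[
\log\frac{1+a_j(h)}{1+a_j(h/B_0)}\le\min\Big\{\log\frac{a_j(h)}{a_j(h/B_0)},\,a_j(h)\Big\}
\le C\min\{1,h^2/\omega_j^2\}.
\]
Splitting the zeros above $Bh$ into dyadic groups and using (\ref{double}), we find
\[
c\Psi(h)\le C\nu_*(Bh)+C\sum_{m\ge0}(2^mB)^{-2}\nu_*(2^{m+1}Bh)\le C\nu_*(Bh)+CB^{-1/2}\Psi(h),
\]
with constants independent of $B$. For a large fixed $B$ this gives $\nu_*(Bh)\ge c\Psi(h)$. Taking $h=\omega/B$ and using
(\ref{Psi}) again, we get the lower bound.

(ii) For real $x,y$ we have $|\cos(x+iy)|\le\cosh y$. So (\ref{rep}) gives $|F(\omega)|\le F(i|\omega|)$ for all complex
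$\omega$. Fix $\tau\ge1$. For large $L$ the frequency $\omega=\tau/\lambda(L)$ lies in $[1/\lambda(L),\omega_0]$. By
(\ref{crit}) and Lemma \ref{l:scales}(i),
\begin{equation}\label{window}
c_\eps\tau^{4/3-\eps}\le\Phi(\omega)\asymp\Psi(\omega)\le C_\eps\tau^{4/3+\eps}.
\end{equation}
In view of (\ref{T3}), the family is locally bounded, and thus normal. Let $f$ be a limit. It is even and $f(0)=1$. The stated
bounds for $f(\tau)$ and $f(i\tau)$ follow from (\ref{T1}), (\ref{T3}) and (\ref{window}). Since
$\max_{|z|\le\tau}|f(z)|=f(i\tau)$, the order of $f$ is $4/3$. The assertions on the zeros follow from Hurwitz's theorem, part
(i) and (\ref{window}).\hfill$\Box$

\section{Auxiliary results}

\noindent\textbf{Proof of Lemma \ref{l:scales}.}
Let $w(r)=r^2u(r)$ with $u=\pi_2$ or $u=\Delta$. By Proposition \ref{p:RC}(b), for $r\le r'$ the ratio $w(r')/w(r)$ lies between
$c_\eps(r'/r)^{3/2-\eps}$ and $C_\eps(r'/r)^{3/2+\eps}$. Hence, for any $r,r',y\ge1$,
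\begin{equation}\label{inv}
w(r')/w(r)\asymp y\quad\Longrightarrow\quad c_\eps y^{2/3-\eps}\le r'/r\le C_\eps y^{2/3+\eps}.
\end{equation}
(If $r'<r$, the hypothesis forces $r'\asymp r$ and $y\asymp1$.)

For $\rho=\rho(\omega)$ we have $\omega\lambda(\rho)\le1<\omega\lambda(\rho+1)\le4\omega\lambda(\rho)$. Now (\ref{inv}) with
$u=\pi_2$ gives (i).

With $u=\Delta$, (\ref{inv}) and the first relation of Proposition \ref{p:RC}(d) give the bounds for $\xi_s/\xi_t$. They imply
$\Delta(\xi_s)\le C|s/t|^{1/4}\Delta(\xi_t)$ for $0<|s|\le|t|$. By Proposition \ref{p:RC}(d) and (\ref{sums}),
\[
0\le\frac d{ds}\phi_s[e]\le C\xi_s^2\Delta(\xi_s)^2\le C\,\frac{\Delta(\xi_s)}{|s|}
\le C|s|^{-3/4}|t|^{-1/4}\Delta(\xi_t).
\]
Integrating from $0$ to $t$ and using the continuity of $\phi_s[e]$, we complete the proof of (ii).

We have $\Phi(\omega)=\omega^2L^2(R\,\pi_2(R))^2$, and $r\pi_2(r)\le Cr'\pi_2(r')$ for $r\le r'$. So $\Phi(\omega)$ is comparable
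to the smaller of the values of this expression at $R=n_*$ and at $R=\rho(\omega)$. By (i), the second value is comparable to
$\Psi(\omega)$. Finally, (i) and (ii) show that $\rho(\omega)$, $\xi_t$ and $L$ lie between $c_\eps y^{-2/3+\eps}$ and
$C_\eps y^{-2/3-\eps}$ with $y=\omega$, $y=|p-1/2|$ and $y=L^{-3/2}$ respectively (for $p=1/2$ the length $\xi_t$ drops out).
Thus $R=\delta^{-2/3+o(1)}$. Since $(R\,\pi_2(R))^2=R^{1+o(1)}$, we obtain (\ref{T4}).\hfill$\Box$

\medskip

\noindent\textbf{Proof of Lemma \ref{l:sum}.}
Put $r=n/\sqrt k$. If $r<1$, the bound is trivial, because $D$ has at most $Cn^2$ links. Let $r\ge1$. For any set $V$ of at most
$k$ links, we separate the links within distance $r$ of $V$ from the others. Then (\ref{sums}) gives
\begin{equation}\label{one}
\sum_x\pi_2(\dist(x,V))^2\le Ckr^2\pi_2(r)^2+Cn^2\pi_2(r)^2\le Cn^2\pi_2(r)^2,
\end{equation}
where $x$ runs over the links of $D$. Again by (\ref{sums}),
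\begin{equation}\label{two}
\sum_x\pi_2(\dist(x,\partial D))\le Cn^2\pi_2(n)\le Cn^2\pi_2(r).
\end{equation}

Set $b_i=\dist(x_i,\partial D)$, $d_i^-=\min_{j<i}\dist(x_i,x_j)$ and $d_i^+=\min_{j>i}\dist(x_i,x_j)$, an empty minimum being
$\infty$. Then $\pi_2(d_i)\le\pi_2(b_i)+\pi_2(d_i^-)+\pi_2(d_i^+)$. Multiplying out, we get $3^k$ terms, indexed by the
partitions of $\{1,\dots,k\}$ into sets $I_0,I_-,I_+$. By the Cauchy--Schwarz inequality, the sum of such a term over $\bar x$
is at most $(\Sigma_-\Sigma_+)^{1/2}$, where
\[
\Sigma_\pm=\sum_{\bar x}\prod_{i\in I_0}\pi_2(b_i)\prod_{i\in I_\pm}\pi_2(d_i^\pm)^2 .
\]
In $\Sigma_-$ the factor with index $i$ depends only on $x_1,\dots,x_i$. So we can sum successively over
$x_k,x_{k-1},\dots,x_1$, using (\ref{one}) for $i\in I_-$ and (\ref{two}) for $i\in I_0$. In $\Sigma_+$ we sum in the opposite
order. This gives
\[
\Sigma_\pm\le(Cn^2)^k\,\pi_2(r)^{|I_0|+2|I_\pm|}.
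\]
Hence $(\Sigma_-\Sigma_+)^{1/2}\le(Cn^2\pi_2(r))^k$, and the lemma follows.\hfill$\Box$

\end{document}
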